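# Compact Kähler manifolds with almost nonnegative bisectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mok classified the compact Kähler manifolds of nonnegative bisectional curvature, and Fang conjectured that the simply connected case persists under almost nonnegative curvature. This was known under an additional upper curvature bound or lower volume bound. We remove these bounds: if the bisectional curvature times the squared diameter is at least $-\varepsilon(n)$, then the universal cover is biholomorphic to the product of $\mathbb C^m$ and a compact Hermitian symmetric space. The main step excludes the non-symmetric rational homogeneous manifolds, however collapsed the metric is. The proof also uses the recent solution of the Campana–Peternell conjecture by Jiang and Li, and the Kähler cone theorem.

## 1. Introduction

This paper concerns the stability of the generalized Frankel conjecture. We ask *how much of the complex structure is determined by a Kähler metric whose bisectional curvature may be slightly negative*.

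Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n$. Write $BK\ge-\varepsilon$ if $R(u,\bar u,v,\bar v)\ge-\varepsilon|u|^2|v|^2$ for all $(1,0)$-vectors $u,v$. We call a complex manifold *Hermitian symmetric* if it is biholomorphic to a Hermitian symmetric space of compact type. Extending the theorems of Mori and Siu–Yau, Mok [M1] proved that if $BK\ge0$, then the universal cover of $X$ is $\mathbb C^m\times S$ with $S$ Hermitian symmetric. Fang's conjecture [F] (see also [Hu]), in its uniform form for Kähler metrics, is the following.

> $(\star)$ *There is $\varepsilon(n)>0$ such that, if $X$ is simply connected and $BK\cdot\operatorname{diam}^2\ge-\varepsilon(n)$, then $X$ is diffeomorphic to a Hermitian symmetric manifold.*

Improving on results of [F], Huang [Hu] proved this with $\varepsilon$ depending also on an upper sectional curvature bound. The work of Bamler, Cabezas-Rivas and Wilking [BCW] replaces that bound by a lower volume bound. Both arguments take a smooth noncollapsed limit of Ricci flows, and neither covers collapsing metrics.

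Our first result proves $(\star)$, with a holomorphic conclusion and for any fundamental group.

**Theorem 1.1.** *There is $\varepsilon(n)>0$ such that, if $BK\cdot\operatorname{diam}^2\ge-\varepsilon(n)$, then the universal cover of $X$ is biholomorphic to $\mathbb C^m\times S$ with $S$ Hermitian symmetric. In particular, for simply connected $X$ the following are equivalent.*

1. *$X$ has a Kähler metric with $BK\cdot\operatorname{diam}^2\ge-\varepsilon(n)$.*
2. *$X$ is Hermitian symmetric.*

On a Fano manifold the diameter can be replaced by the Kähler class. We normalize $c_1$ to be the class of the Ricci form, and for classes we write $\alpha\le\beta$ if $\beta-\alpha$ is nef.

**Theorem 1.2.** *There is $\delta(n)>0$ such that for a Fano manifold $X$ of dimension $n$ the following are equivalent.*

1. *$X$ has a Kähler metric with $[\omega]\le c_1(X)$ and $BK\ge-\delta(n)$.*
2. *$X$ is Hermitian symmetric.*

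The central case of both theorems is the homogeneous one.

**Theorem 1.3.** *If $M$ is rational homogeneous but not Hermitian symmetric, there is $\delta>0$ such that no Kähler metric with $[\omega]\le c_1(M)$ has $BK\ge-\delta$.*

Every such $M$ has Hermitian metrics of nonnegative Griffiths curvature (see [U]), so the Kähler condition must be used in an essential way. We move the dual metrics by automorphisms chosen to minimize a Kempf–Ness type function (compare Paul's stable pairs [Pa]), and pass to a weak limit. The limit is a Hermitian expression in holomorphic vector fields. The Kähler condition forces these fields to commute, and this contradicts the minimization.

**Remark 1.4.** We use two results from recent preprints.

- **(CP)** *A Fano manifold with nef tangent bundle is rational homogeneous* (Jiang–Li [JL, Corollary 37.2]). This was already known in dimension at most five; see [Ka].
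- **(Cone)** *On a compact Kähler manifold $Y$, the dual of the nef cone is generated by its part on which $K_Y\ge0$ and by rational curves $\Gamma$ with $0<-K_Y\cdot\Gamma\le2\dim Y$* ([HP], [Ou]; see [HX, Theorem 1.3]). For projective $Y$ this is Mori's theorem.

Theorem 1.3 uses neither, Theorem 1.2 uses (CP), and Theorem 1.1 uses both.

**Organization.** Section 2 collects general implications of the curvature bound. Theorems 1.3, 1.2 and 1.1 are proved in Sections 3, 4 and 5, in that order. Appendix A proves two facts about vector fields on rational homogeneous manifolds.

## 2. General implications of a lower bisectional curvature bound

We write $dd^c=\sqrt{-1}\partial\bar\partial$, $\Delta=\operatorname{tr}_\omega dd^c$, and $\operatorname{av}$ for the volume average. Integral norms use the normalized volume. When discussing a sequence of manifolds we usually omit the index $j$. Then $C$ is independent of $j$, and $o(1)$ tends to zero uniformly as $j\to\infty$.

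For a Hermitian bundle $E$ with curvature $\Theta$, the Griffiths bound $\Theta\ge-\eta$ is equivalent to $dd^c\log|\xi|^2\ge-\eta$ on $E^*\setminus0$. It passes to quotients, and gives the bound $-p\eta$ on $\Lambda^pE$.

### 2.1. Closed (1,1)-forms

In this subsection and the next, $\operatorname{diam}\le1$ and $BK\ge-\varepsilon$ with $\varepsilon$ small. We freely use the standard consequences of a lower Ricci bound [LY, CC]: volume doubling, Gaussian heat kernel bounds, the Harnack and mean value inequalities, and cutoff functions with bounded gradient and Laplacian. None of these needs a volume bound. In particular, $e^{t\Delta}u$ converges to $\operatorname{av}u$ at a uniform exponential rate, and for a constant $b\ge0$,
$$\Delta u\ge-b\quad\Longrightarrow\quad\sup u\le\operatorname{av}u+Cb.\tag{2.1}$$

On real $(1,1)$-forms, the nonpositive Hodge Laplacian is
$$(\Delta_H\phi)_{p\bar q}=(\Delta\phi)_{p\bar q}+R_{p\bar qk\bar l}\phi_{l\bar k}-\tfrac12(R_{p\bar k}\phi_{k\bar q}+\phi_{p\bar k}R_{k\bar q}).$$
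In a unitary eigenframe of $\phi$, with eigenvalues $\phi_p$, this gives
$$(\Delta\phi-\Delta_H\phi)_{p\bar p}=\sum_kR_{p\bar pk\bar k}(\phi_p-\phi_k),\qquad\langle\Delta\phi-\Delta_H\phi,\phi\rangle\ge-C\varepsilon|\phi|^2.\tag{2.2}$$

The next proof adapts the heat flow argument of Ni–Tam [NT] and Liu's three-circle argument [Liu].

**Proposition 2.1.** *Let $\theta\ge0$ be a smooth closed $(1,1)$-form with $\operatorname{av}\operatorname{tr}\theta\le1$. Write $\theta=\hat\theta+dd^cu$ with $\hat\theta$ harmonic. Then:*

1. *$-C\sqrt\varepsilon\,\omega\le\hat\theta\le C\omega$;*
2. *$t\,e^{t\Delta}\operatorname{tr}\theta\le C$ for $0<t\le2$;*
3. *$\operatorname{osc}u\le C\log(2+\sup\operatorname{tr}\theta)$.*

By approximation, (1) also holds for nef classes.

*Proof.* (1) Put $\theta_t=\hat\theta+dd^ce^{t\Delta}u$, so that $\partial_t\theta_t=\Delta_H\theta_t$ and $\tau=\operatorname{tr}\theta_t\ge0$. Let $\phi=\theta_t+2\varepsilon t\tau\omega$. Where $\phi\ge0$ has a unit null vector $e$,
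$$((\partial_t-\Delta)\phi)(e,\bar e)\ge2\varepsilon\tau-\varepsilon\operatorname{tr}\phi=\varepsilon\tau(1-2n\varepsilon t).$$
The tensor maximum principle gives $\phi\ge0$ for $t\le1/(2n\varepsilon)$.

For $t\ge1$ we have $\tau\le C$ and $\|\theta_t-\hat\theta\|_2=\|e^{t\Delta}\Delta u\|_2\le Ce^{-t/C}$. By (2.2) and the mean value inequality, the same decay holds pointwise for $t\ge2$. Taking $t=\varepsilon^{-1/2}$ gives the lower bound. The upper bound follows because $\operatorname{tr}\hat\theta$ is a constant, at most $1$.

(2) By (1), $dd^cu\ge-C_0\omega$. Fix $x$ and let $d=d(x,\cdot)$. The second variation formula gives $\nabla^2d(J\nabla d,J\nabla d)\le d^{-1}+C_1$ in the barrier sense.

Choose $b$ with $b'(r)=Ae^{-(C_1+1)r}/r$. On the unit $(1,0)$-vector in the direction $\nabla d$, the form $dd^cb(d)$ is at most $-b'(d)/2$. This is less than $-C_0$ if $A$ is large. Hence $u-b(d)$ has no local maximum in $X\setminus\{x\}$, and
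$$u\le u(y)+A\log^+(d/\sqrt t),$$
where $y$ maximizes $u$ on $\bar B(x,\sqrt t)$. The Gaussian upper bound gives $e^{3t\Delta}u(y)-u(y)\le C$, so $\int_{2t}^{3t}\tau(y,s)\,ds\le C$. By the Harnack inequality, $t\,\tau(x,t)\le C$.

(3) Use $u-\operatorname{av}u=-\int_0^\infty e^{t\Delta}\Delta u\,dt$. The integrand is bounded by $\min(1+\sup\operatorname{tr}\theta,\,C/t)$ for $t\le1$, and by $Ce^{-t/C}$ afterwards. ∎

### 2.2. Bundles of small degree

**Proposition 2.2.** *Consider a sequence with $\varepsilon\to0$. Let $(E,k_0)$ be Hermitian holomorphic bundles of rank $m\le n$ with $\Theta_0\ge-\varepsilon\omega$ and $c_1(E)\cdot[\omega]^{n-1}\le o(1)[\omega]^n$. Then $E$ has a metric $k$ with*
$$|\Theta_k|=o(1),\qquad k\le(1+o(1))k_0,\qquad\operatorname{av}|k_0^{-1}k-I|=o(1).$$

*Proof.* Run Donaldson's flow $k_t^{-1}\partial_tk_t=-\Phi_t$, where $\Phi_t=\operatorname{tr}_\omega\Theta_t$. It exists for all time, and $(\partial_t-\Delta)\Phi_t=0$ [Do]. Hence $\Phi_t\ge-n\varepsilon$ and $k_t\le e^{n\varepsilon t}k_0$. Apply Proposition 2.1(2) to $\operatorname{tr}_E\Theta_0+m\varepsilon\omega$, whose average trace is $o(1)$. We obtain
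$$t|\Phi_t|=o(1)\qquad(0<t\le2).\tag{2.3}$$
Also $\operatorname{av}\log\det(k_0^{-1}k_1)=o(1)$. So $k=k_1$ has all the required properties once we show that $t|\Theta_t|=o(1)$ on $(0,1]$.

Suppose that, along a subsequence, $t|\Theta_t|$ first reaches a fixed $\delta\in(0,1)$ at $(x,t_0)$ with $t_0\le1$. Rescale $\omega$ and time so that $t_0=1$, and put $B_r=B(x,r)$. The estimates above still hold.

In the Bochner formula for $\Theta_t$, the curvature of $X$ acts on the real $(1,1)$-forms that are its components. So (2.2) gives
$$(\partial_t-\Delta)|\Theta|^2\le-C^{-1}|\nabla\Theta|^2+C(\varepsilon+|\Theta|)|\Theta|^2.$$
As $|\Theta|\le2$ on $[\frac12,1]$, the mean value inequality and a cutoff yield
$$\int_{1/2}^1\operatorname{av}_{B_1}|\Theta|^2\,dt\ge\delta^2/C,\qquad\int_{1/2}^1\operatorname{av}_{B_2}|\nabla\Theta|^2\,dt\le C.\tag{2.4}$$

For $t\in[\frac12,1]$ write the dual metrics as $k_0^*=k_t^*(Q\,\cdot,\cdot)$. Then $0<Q\le1+o(1)$ and $-\log\det Q=\int_0^t\operatorname{tr}\Phi_s\,ds$. The function $\tau_s=\operatorname{tr}\Phi_s+mn\varepsilon\ge0$ solves the heat equation, so $\operatorname{av}_{B_3}\tau_s\le C\tau_{s+1}(x)=o(1)$ for $s\le1$. Thus $\operatorname{av}_{B_3}|Q-I|=o(1)$.

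Let $-G_t$ be the curvature of $(E^*,k_t^*)$ and $\nabla$ its connection. Then $G_0=G_t+\bar\nabla(Q^{-1}\nabla Q)$, so
$$\Psi:=QG_t+\bar\nabla\nabla Q+\varepsilon\omega Q=Q(G_0+\varepsilon\omega)+\bar\nabla Q\,Q^{-1}\nabla Q.$$
Both terms on the right are Griffiths nonnegative. Taking the full trace and using (2.3),
$$|\Psi|+|\nabla Q|^2\le C\operatorname{tr}\Psi=C\Delta(\operatorname{tr}Q-m)+o(1).$$
Integration against a cutoff gives $\operatorname{av}_{B_2}(|\Psi|+|\nabla Q|^2)=o(1)$.

Finally, pair the definition of $\Psi$ with $\chi G_t$, where $\chi$ is a cutoff supported in $B_2$ and equal to $1$ on $B_1$. Integrate the term $\bar\nabla\nabla Q$ by parts. The second bound in (2.4) then gives $\int_{1/2}^1\operatorname{av}_{B_1}|\Theta|^2\,dt=o(1)$, contradicting the first. ∎

### 2.3. Quotients by small rational curves

A rational curve is a nonconstant map $u:\mathbb P^1\to X$. It is *free* if $u^*T_X$ is nef. If $BK\ge-\varepsilon$, every rational curve of area less than $2\pi/\varepsilon$ is free, because each line bundle quotient of $u^*T_X$ has degree greater than $-1$.

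Call the homology class of a rational curve *indecomposable* if it is not a sum of two or more such classes. The following is a Kähler variant of known smoothness results for contractions; compare [DPS] and [JL, Lemma 36.1].

**Proposition 2.3.** *Let $I$ be a finite set of indecomposable classes, all of whose rational curves are free. There is a holomorphic submersion $f_I:X\to X_I$ onto a compact Kähler manifold whose fibers are the equivalence classes for chains of these curves. The fibers are projective and rationally connected.*

*Proof.* By indecomposability and Gromov compactness, these curves form a compact family. By freeness it is smooth, with submersive evaluation map. So the marked chains of length $l$ form a compact manifold $\mathcal C_l$ whose endpoint maps $s,t:\mathcal C_l\to X$ are submersions.

By Campana [C1, C2], there is an almost holomorphic fibration whose very general fibers are the equivalence classes. These fibers are projective and rationally connected; let $r$ be their dimension. The associated foliation is defined by a form $\Omega\in H^0(X,\Omega_X^{n-r}\otimes L)$ whose zero set $Z$ has codimension at least two.

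A general member of each component of the family lies in a general fiber, so $L$ has degree zero on all members. By freeness, the pullback of $\Omega$ to a member, as a section of $u^*(\Omega_X^{n-r}\otimes L)$, vanishes everywhere or nowhere. Hence $Z$ is a union of equivalence classes.

By Baire's theorem and semicontinuity, there is $l$ with $\dim t(s^{-1}(x))\ge r$ for every $x$. Given $x$, choose a chain $c\in s^{-1}(x)$ at which $dt|_{\ker ds}$ has rank at least $r$. Vectors in $dt(\ker ds)$ contract $\Omega$ to zero, since this holds for chains starting at very general points. A local section of $t$ through $c$ therefore gives $r$ pointwise independent vector fields near $t(c)$ that contract $\Omega$ to zero. There $\Omega$ is a function times a nowhere vanishing form, so $t(c)\notin Z$. It follows that $x\notin Z$.

Thus the foliation is regular. A regular foliation on a compact Kähler manifold with a compact rationally connected leaf is given by a submersion [Hö, Corollary 2.11]. The base carries the Kähler form $f_{I*}\omega^{r+1}$. By Baire's theorem, some $\mathcal C_l$ maps onto $X\times_{X_I}X$, so every fiber is one equivalence class. ∎

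## 3. Proof of Theorem 1.3

We prove a version for submanifolds, which will later be applied to fibers.

**Theorem 3.1.** *Let a rational homogeneous manifold $M$ be embedded in Kähler $n$-folds $(X_j,\omega_j)$, with normal bundles of trivial determinant. If $BK(\omega_j)\ge-\varepsilon_j$ and $\varepsilon_j[\omega_j|_M]\to0$, then $M$ is Hermitian symmetric.*

*Proof.* The hypotheses pass to each factor of $M$. So assume that $M=G/P$ with $G$ simple and simply connected, and suppose that $M$ is not Hermitian symmetric. Fix a maximal compact subgroup $K$ and a $K$-invariant Kähler form $\omega_0$.

By a *cometric* we mean a semipositive Hermitian form $H=H^{p\bar q}\xi_p\bar\xi_q$ on $T^*M$. Put $\|H\|=\int_M\operatorname{tr}_{\omega_0}H\,\omega_0^{\dim M}$. A vector field $v\in\mathfrak g$ defines the cometric $|v|^2:\xi\mapsto|\xi(v)|^2$.

Let $N$ be the normal bundle, $q$ its rank, and $\nu_j$ a holomorphic frame of $\det N^*$. Let $\hat H_j$ be $|\nu_j|^2$ times the dual of the metric $\omega_j|_M$. Since $T_M\otimes\det N$ and $\det N$ are quotients of $\Lambda^{q+1}T_{X_j}|_M$ and $\Lambda^qT_{X_j}|_M$,
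$$dd^c\log\hat H_j\ge-n\varepsilon_j\omega_j,\qquad dd^c\log|\nu_j|^2\ge-n\varepsilon_j\omega_j.\tag{3.1}$$

**Step 1: the choice of automorphisms.** Let $\rho_i$ be the fundamental representations of $G$, with $K$-invariant norms and highest weight vectors $v_i^+$. Fix small numbers $\lambda_i>0$, depending only on $G$ and linearly independent over $\mathbb Q$. Using operator norms, consider
$$g\longmapsto\log\|g_*\hat H_j\|-\sum_i\lambda_i\log\|\rho_i(g)\|.$$
For a basis $v_a$ of $\mathfrak g$, the cometric $\hat H_j$ dominates a positive multiple of $\sum|v_a|^2$. Hence $\|g_*\hat H_j\|\ge c_j\|\mathrm{Ad}_g\|^2$. For small $\lambda_i$ the function is therefore proper and bounded below, and it attains its minimum at some $g_j$.

Set $H_j=g_{j*}\hat H_j/\|g_{j*}\hat H_j\|$ and $w_{ij}=\rho_i(g_j)/\|\rho_i(g_j)\|$. Then
$$\log\|g_*H_j\|\ge\sum_i\lambda_i\log\|\rho_i(g)w_{ij}\|\qquad\text{for all }g\in G.\tag{3.2}$$
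Along a subsequence, $w_{ij}\to w_i$ with $\|w_i\|=1$. By the Cartan decomposition of $g_j$, there is a single $\sigma\in K$ such that the image of each $w_i$ contains $\rho_i(\sigma)v_i^+$.

**Step 2: the limit cometric.** As in [Zh, proof of Proposition 2.1], we twist by a Kähler potential so that only the class of the lower bound in (3.1) matters. Write
$$n\varepsilon_j\,g_{j*}(\omega_j|_M)=\eta_j+dd^cu_j,\qquad\sup u_j=0,$$
with $\eta_j$ invariant under $K$. Then $\eta_j\to0$ smoothly. By the uniform Skoda integrability estimate, $e^{-u_j}\to1$ in $L^1$.

Put $\tilde H_j=e^{u_j}H_j$. Then $\|\tilde H_j\|\le1$ and $dd^c\log\tilde H_j\ge-o(1)\omega_0$. Apply the sub-mean value and Caccioppoli inequalities to $\tilde H_j(\xi)$ for constant covectors $\xi$ in charts. They bound $\tilde H_j$ in $L^\infty\cap W^{1,2}$.

A subsequence thus converges almost everywhere, strongly in $L^2$ and weakly in $W^{1,2}$, to a bounded cometric $H$ with $dd^cH\ge0$ on $T^*M$. Also $H_j\to H$ in $L^1$. Hence $\|H\|=1$, and (3.2) gives
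$$\log\|g_*H\|\ge\sum_i\lambda_i\log\|\rho_i(g)w_i\|\qquad\text{for all }g\in G.\tag{3.3}$$
By Proposition A.1, $H=\sum_a\epsilon_a|v_a|^2$, where the $v_a\in\mathfrak g$ are now linearly independent and $\epsilon_a=\pm1$.

**Step 3: the fields commute.** The dual of a Kähler metric satisfies
$$H^{p\bar k}\partial_pH^{i\bar l}-H^{p\bar l}\partial_pH^{i\bar k}=0.\tag{3.4}$$
Up to a constant, $\tilde H_j$ is $e^{s_j}$ times such a dual, where $s_j=u_j+\log|\nu_j|^2\circ g_j^{-1}$. By (3.1), $dd^cs_j\ge-\eta_j$, so $\nabla s_j\to0$ in $L^1$. For $\tilde H_j$ the left side of (3.4) is $O(|\nabla s_j|)$. Therefore $H$ satisfies (3.4), which reads
$$\sum_{a<b}\epsilon_a\epsilon_b\,[v_a,v_b](x)\otimes\overline{(v_a\wedge v_b)(y)}=0$$
for $x=y$. By polarization this holds for all $x,y$. The sections $v_a\wedge v_b$ are linearly independent by Proposition A.2. So $V=\operatorname{span}(v_a)$ is abelian.

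**Step 4: the contradiction.** Suppose first that $V$ consists of nilpotent elements. Then it lies in the nilradical of a Borel subalgebra. Let $\gamma$ be the cocharacter given by the sum of the corresponding positive coroots. As $t\to0$,
$$\|\gamma(t)_*H\|=O(|t|^4),\qquad\|\rho_i(\gamma(t))w_i\|\ge c|t|^{N_i},$$
where $N_i$ depends only on $G$. This contradicts (3.3), since we may assume $\sum\lambda_iN_i<4$.

Otherwise some element of $V$ has a nonzero semisimple part, and this part commutes with $V$. So a nontrivial cocharacter $\gamma$ centralizes $V$ and fixes $H$. Let $p_i\le q_i$ be the extreme weights of $\gamma$ occurring in the image of $w_i$. Letting $t\to\infty$ and $t\to0$ in (3.3) gives
$$\sum\lambda_iq_i\le0\le\sum\lambda_ip_i.$$
Thus $p_i=q_i$, and rational independence forces $p_i=q_i=0$ for all $i$. Hence $\sigma^{-1}\gamma\sigma$ fixes every $v_i^+$. The common stabilizer of these vectors is a maximal unipotent subgroup, which contains no nontrivial torus. This is a contradiction. ∎

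Theorem 1.3 follows by taking $X_j=M$.

## 4. Proof of Theorem 1.2

The symmetric Kähler–Einstein metric gives (2)⇒(1). The converse is the case $F_j=X_j$ of the following statement.

**Theorem 4.1.** *Let $F_j$ be Fano submanifolds with trivial normal bundle in Kähler $n$-folds $(X_j,\omega_j)$. Suppose that $BK(\omega_j)\ge-\varepsilon_j$ and $\varepsilon_j[\omega_j|_{F_j}]\le\delta_jc_1(F_j)$ with $\delta_j\to0$. Then $F_j$ is Hermitian symmetric for all large $j$.*

*Proof.* Otherwise we may assume that no $F_j$ is Hermitian symmetric. Let $\zeta=c_1(\mathcal O_{\mathbb P(T_{F_j})}(1))$. As in (3.1), $T_{F_j}$ is a quotient of an exterior power of $T_{X_j}$. So $\zeta+n\delta_jc_1(F_j)$ is nef, and $\zeta+\delta c_1(F_j)$ is ample for $\delta>n\delta_j$.

Fano manifolds of dimension at most $n$ form a bounded family [KMM]. So the $F_j$ are the fibers of one smooth projective family of Fano manifolds over points $s_j$. Let $S$ be a minimal closed subset of the base containing $s_j$ for infinitely many $j$, and discard the other indices. Then $S$ is irreducible, and every nonempty Zariski open subset of $S$ contains $s_j$ for all large $j$.

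For each rational $\delta>0$, the class $\zeta+\delta c_1$ is ample over a nonempty Zariski open subset of $S$. Hence a very general fiber $F$ has nef tangent bundle. By (CP) it is rational homogeneous. In particular $T_F$ is globally generated and $H^1(F,T_F)=0$, and together these conditions are Zariski open. Therefore $F_j$ is rational homogeneous for large $j$.

There are only finitely many such manifolds of dimension at most $n$. Along a subsequence they all coincide, and Theorem 3.1 gives a contradiction. ∎

## 5. Proof of Theorem 1.1

We prove a more precise statement, parallel to the structure theorem of Demailly–Peternell–Schneider [DPS] for nef tangent bundles.

**Theorem 5.1.** *There is $\varepsilon(n)>0$ such that, if $BK\cdot\operatorname{diam}^2\ge-\varepsilon(n)$, then there is a holomorphic map $f:X\to Y$ with the following properties.*

1. *$f$ is a holomorphic fiber bundle with Hermitian symmetric fiber $S$.*
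2. *$Y$ is a finite étale quotient of a complex torus.*

Either $S$ or $Y$ may be a point. The pullback of $f$ to the universal cover $\mathbb C^m$ of $Y$ is trivial by Grauert's Oka principle. Since symmetric metrics have $BK\ge0$, Theorem 1.1 follows.

*Proof.* Take a sequence with $\operatorname{diam}=1$ and $BK\ge-\varepsilon$, where $\varepsilon\to0$. It suffices to prove the conclusion along a subsequence. Constants may depend on the sequence.

**Step 1: the fibration.** Let $a=a_j>0$ satisfy $\varepsilon a\to0$. Apply Proposition 2.3 to the finite set of all indecomposable classes of area at most $a$. We get a submersion $f:X\to Y$ contracting every rational curve of area at most $a$.

Choose the subsequence and the $a_j$ so that the fiber dimension $r$ is constant and as large as possible. Then, for some $c>0$,
$$\text{every rational curve not contracted by }f\text{ has area at least }c/\varepsilon.\tag{5.1}$$
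Indeed, otherwise we could enlarge $a_j$ along a subsequence and increase $r$.

Let $I$ be a minimal set of these classes with $f_I=f$. Every curve in a fiber $F$ is homologous to a rational combination of the classes in $I$ [Ko, IV.3.13.3]. By minimality, for $\Gamma\in I$ the map $f_{I\setminus\{\Gamma\}}$ does not contract $\Gamma$. Pairing with the pullback of a Kähler class from its base shows that the coefficient of $\Gamma$ is nonnegative.

Freeness gives $c_1(X)\cdot\Gamma\ge4\pi$, while $[\omega]\cdot\Gamma\le a$. Since $H^{2,0}(F)=0$, Kleiman's criterion gives $[\omega|_F]\le a\,c_1(F)$. So $F$ is Fano. By Theorem 4.1, all fibers are Hermitian symmetric for large $j$. They are locally rigid, so $f$ is a fiber bundle by the Fischer–Grauert theorem.

This proves (1). It remains to treat $Y$ when $m=\dim Y>0$.

**Step 2: cohomological estimates.** For $I'\subset I$, the class $f_{I'}^*c_1(X_{I'})$ vanishes on $I'$ and is at least $4\pi$ on $I\setminus I'$. Start with $I'=\emptyset$, and subtract from $[\omega]$ the largest multiple of this class that leaves it nonnegative on $I$. Replace $I'$ by the set where the result vanishes, and repeat. The final class vanishes on the fibers, so
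$$[\omega]=\alpha+f^*\beta,\qquad\alpha=\sum_{I'}\tau_{I'}\,f_{I'}^*c_1(T_{X_{I'}/Y}),\qquad\tau_{I'}\ge0,\quad\sum\tau_{I'}\le a.$$

After a finite étale base change, the structure group of $f$ is the semisimple group $G=\operatorname{Aut}^0(S)$, and $\alpha$ comes from a class in $H^2_G(S,\mathbb R)$. This has two consequences.

- We have $f_*\alpha^{r+1}=0$, because $H^2_G(\mathrm{pt},\mathbb R)=0$. With $v=\int_F\omega^r$ we get $f_*[\omega]^{r+1}=(r+1)v\beta$, so $\beta$ is a Kähler class.
- Every rational curve in $Y$ has a lift on which $\alpha$ is nonpositive. Indeed, by Grothendieck's theorem the bundle over $\mathbb P^1$ reduces to a maximal torus. The fixed points of the torus give sections, and their $\alpha$-degrees sum to zero by Weyl symmetry.

By (5.1), rational curves in $Y$ therefore have $\beta$-degree at least $c/\varepsilon$. Now (Cone) gives the upper bound in
$$-C\varepsilon\beta\le c_1(Y)\le C\varepsilon\beta.\tag{5.2}$$
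Each $f_{I'}^*T_{X_{I'}}$ is a quotient of $T_X$, so $f_{I'}^*c_1(X_{I'})+n\varepsilon[\omega]$ has a semipositive representative. Taking $I'=I$, multiplying by $\omega^r$ and pushing forward gives the lower bound.

These inequalities also give $\alpha\ge-C\varepsilon a([\omega]+f^*\beta)$. So $\alpha+\delta f^*\beta$ is nef for some $\delta=o(1)$. Put $d_i=(\alpha+\delta f^*\beta)^{r+i}\cdot f^*\beta^{m-i}$. Then $d_1=(r+1)\delta d_0$, and the Khovanskii–Teissier inequalities give $d_i=o(d_0)$ for $i\ge1$. Expanding $[\omega]=(\alpha+\delta f^*\beta)+(1-\delta)f^*\beta$, we find for $l\le m$
$$f^*\beta\le(1+o(1))[\omega],\qquad\binom nl\frac{f^*\beta^l\cdot[\omega]^{n-l}}{[\omega]^n}=\binom ml+o(1).\tag{5.3}$$

**Step 3: a Kähler metric on $Y$.** Give $E=f^*T_Y$ the quotient metric $k_0$. By (5.2) and (5.3), Proposition 2.2 provides a metric $k$ on $E$. Let $\kappa=k(df\,\cdot,df\,\cdot)$, so that $0\le\kappa\le(1+o(1))\omega$.

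Choose $\lambda\to0$ with $\varepsilon+\sup|\Theta_k|=o(\lambda)$, and put $A=\sqrt\lambda$. The class $\beta'=\beta-c_1(Y)/\lambda$ lies between $(1-o(1))\beta$ and $(1+o(1))\beta$. It is therefore Kähler and also satisfies (5.3). Let $\hat\beta,\hat\beta'$ be the harmonic representatives of $f^*\beta,f^*\beta'$. Proposition 2.1(1) and (5.3) give
$$-o(1)\omega\le\hat\beta\le(1+o(1))\omega,\qquad\operatorname{tr}\hat\beta=m+o(1),\qquad\hat\beta'-\hat\beta=o(1).$$
So at each point the top $m$ eigenvectors of $\hat\beta$ span a subspace $\Sigma$ on which $\hat\beta\ge\omega/(2n)$.

For a Kähler form $\theta\in\beta$ write $f^*\theta=\hat\beta+dd^c\varphi_\theta$ with $\operatorname{av}\varphi_\theta=0$, and similarly for $\theta'\in\beta'$. Given such a pair, put $N=\operatorname{osc}\varphi_\theta+\operatorname{osc}\varphi_{\theta'}$. By Yau's theorem [Y], there are Kähler forms $\eta\in\beta$ and $\eta'\in\beta'$ with
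$$\operatorname{Ric}\eta=\operatorname{Ric}\eta'=\lambda(\theta-\theta').$$
We estimate $\eta$ uniformly in the pair $(\theta,\theta')$. The same argument applies to $\eta'$.

Regard $\eta$ also as a metric on $E$, and let $D=\log\det(k^{-1}\eta)$. Then $\Delta(D+\lambda\varphi_\theta-\lambda\varphi_{\theta'})=o(1)$. Moreover, (5.3) with $l=m$ says that $\operatorname{av}(e^D\det k_0^{-1}k)=1+o(1)$. By (2.1),
$$|D|\le\lambda N+o(1).\tag{5.4}$$

Let $\Lambda=\max_\xi|\xi|_k^2/|\xi|_\eta^2$ be the largest eigenvalue of $k^{-1}\eta$. We carry out the Aubin–Yau estimate on $X$, handling the Ricci term as in [Pă]. Let $x$ maximize
$$\log\Lambda+\lambda\varphi_\theta-A\varphi_\eta.$$
Choose a local holomorphic $1$-form $\xi$ on $Y$ that realizes $\Lambda(x)$ and is $\eta$-parallel at $f(x)$. At that point, $\rho=dd^c\log|\xi|^2_\eta$ has $\eta$-trace equal to a Ricci curvature of $\eta$. Thus $\operatorname{tr}_\eta\rho\le\lambda\operatorname{tr}_\eta\theta$. Since $dd^c\log|\xi|_k^2\ge-\lambda\omega$, maximality gives at $x$
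$$f^*(A\eta+\rho-\lambda\theta)\ge(A-\lambda)\hat\beta-\lambda\omega.$$
On $\Sigma$ the right side is at least $(A-C\lambda)\hat\beta>0$. Hence $df|_\Sigma$ is an isomorphism, and taking the $\eta$-trace yields
$$\operatorname{tr}_\eta(\hat\beta|_\Sigma)\le m+o(1)\qquad\text{at }x.\tag{5.5}$$

Since $\kappa\le C\hat\beta$ on $\Sigma$, we get $\Lambda(x)\le Ce^{D(x)}$. Thus
$$\sup\log\Lambda\le C+2\lambda N+A\operatorname{osc}\varphi_\eta.$$
Proposition 2.1(3) gives $\operatorname{osc}\varphi_\eta\le C\log(2+\sup\Lambda)$. As $A\to0$, we conclude that
$$\operatorname{osc}\varphi_\eta+\operatorname{osc}\varphi_{\eta'}\le C+C\lambda N.$$
For each large $j$, iterating $(\theta,\theta')\mapsto(\eta,\eta')$ therefore produces a pair with $N\le C$. Fix such a pair. The resulting $\eta$ satisfies
$$D=o(1),\qquad\Lambda\le C,\qquad|\varphi_\eta|+|\varphi_\theta|\le C.\tag{5.6}$$

**Step 4: $\eta$ is uniformly close to $k$.** By (5.3), (5.6) and Proposition 2.2, $\operatorname{av}\operatorname{tr}(k^{-1}\eta)=m+o(1)$. The determinant is $1+o(1)$, so the arithmetic–geometric mean inequality gives $k^{-1}\eta\to I$ in $L^2$. Hence $\|dd^c\varphi_\eta\|_2=\|\Delta\varphi_\eta\|_2\to0$, and so $\kappa-\hat\beta\to0$ in $L^2$.

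The Bochner formula for the holomorphic section $df$ of $\Omega_X^1\otimes E$ gives
$$(\Delta_H\kappa)_{p\bar q}\ge R_{p\bar qk\bar l}\kappa_{l\bar k}-o(1)g_{p\bar q}\ge-o(1)g_{p\bar q}.$$
By (2.2), the largest eigenvalue $\mu$ of $\kappa-\hat\beta$ satisfies $\Delta\mu\ge-o(1)$ in the barrier sense. So (2.1) gives $\kappa\le\hat\beta+o(1)\omega$ everywhere.

Now (5.5) improves to $\operatorname{tr}(\eta^{-1}k)\le m+o(1)$ at $x$. Together with $D=o(1)$, this gives $\Lambda(x)=1+o(1)$. By (5.6) and the choice of $x$, we have $\Lambda\le1+o(1)$ everywhere. Using $D=o(1)$ once more,
$$k^{-1}\eta=I+o(1)\quad\text{on }X.\tag{5.7}$$
In particular $f^*\eta\le(1+o(1))\omega$, so $\operatorname{diam}(Y,\eta)\le2$.

For nonzero $\xi\in T_y^*Y$ define the continuous function
$$h(\xi)=\max_{x\in f^{-1}(y)}\big(\log|\xi|^2_{k(x)}-A\varphi_\eta(x)\big).$$
For every nowhere vanishing local holomorphic $1$-form $\xi$,
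$$h(\xi)=\log|\xi|_\eta^2+o(1),\qquad dd^ch(\xi)\ge-A\eta.\tag{5.8}$$
The first statement follows from (5.6) and (5.7). For the second, let a smooth function $q$ touch $h(\xi)$ from above at $y$. At a maximizing point of the fiber, $f^*(dd^cq+A\eta)\ge A\hat\beta-\lambda\omega$, which is positive on $\Sigma$. So $dd^cq+A\eta>0$ at $y$. This proves the inequality in the viscosity sense, and hence as currents.

**Step 5: an almost flat metric.** Let $\eta_t$ solve $\partial_t\eta_t=-\operatorname{Ric}\eta_t$ with $\eta_0=\eta$. By (5.2) the class $\beta-tc_1(Y)$ is Kähler for $t\le1$, so the flow exists on $[0,1]$ by [TZ].

Consider an initial interval on which $\eta_t\ge\eta/2$. For a holomorphic $\xi$ that is parallel at a point, $(\partial_t-\Delta_t)\log|\xi|^2_{\eta_t}=0$ there. By (5.8), the maximum of $h(\xi)-\log|\xi|^2_{\eta_t}$ over $\mathbb P(T^*Y)$ grows at rate at most $2mA$. Hence $\eta_t\le(1+o(1))\eta$.

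Write $\theta=\eta+dd^c\psi$, with $|\psi|\le C$ by (5.6). Since $\operatorname{Ric}\eta\le\lambda\theta$,
$$(\partial_t-\Delta_t)\Big(\log\frac{\eta_t^m}{\eta^m}-\lambda\psi\Big)\ge-\lambda\operatorname{tr}_{\eta_t}\eta\ge-2m\lambda.$$
So $\eta_t^m\ge(1-o(1))\eta^m$. By continuity,
$$\eta_t=(1+o(1))\eta\qquad\text{for all }t\in[0,1].\tag{5.9}$$

We claim that $t|Rm(\eta_t)|=o(1)$ on $(0,1]$. Otherwise, along a subsequence, it first reaches a fixed $\delta\in(0,1)$ at $(y,t_0)$. Rescale so that $t_0=1$, and pull back by the exponential map of the time-one metric at $y$. By Shi's estimates, a subsequence converges smoothly, together with the complex structures, to a Kähler–Ricci flow on a small ball for times near $1$. It has $|Rm|=\delta$ at the center at time $1$.

By (5.9) the limit is static, hence Ricci-flat. By (5.8), in converging holomorphic coordinates, its functions $\log|\xi|^2$ are uniform limits of functions with $dd^c\ge-o(1)$. So the limit has $BK\ge0$. A Ricci-flat Kähler metric with $BK\ge0$ is flat, which is a contradiction.

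Thus $(Y,\eta_1)$ has bounded diameter and curvature $o(1)$. By Gromov's theorem [Gr], for large $j$ a finite cover of $Y$ is diffeomorphic to a nilmanifold. Being Kähler, this cover is diffeomorphic to a torus [BG], and therefore biholomorphic to a complex torus [Cat]. This proves (2). ∎

## Appendix A. Vector fields on non-symmetric rational homogeneous manifolds

Let $M=G/P$, with $G$ simple and simply connected, and assume that $M$ is not Hermitian symmetric. Let $o$ be the base point and $\mathfrak n$ the nilradical of $\mathfrak p$, spanned by positive root vectors. The Killing form identifies $T^*_{go}M$ with $\mathrm{Ad}_g\mathfrak n$.

Let $\alpha_i$ be the simple roots, $e_i,f_i$ the Chevalley generators, and $\vartheta$ the highest root. Call $\alpha_i$ *marked* if $e_i\in\mathfrak n$. The *degree* of a root is the sum of its marked coefficients. By our assumption $\mathfrak n$ is not abelian, so $\deg\vartheta\ge2$.

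The first proposition is an analogue of Mok's Hermitian metric rigidity for symmetric spaces [M2]. Like [M1], it exploits the vanishing of curvature along rational curves.

**Proposition A.1.** *A bounded measurable cometric $H$ with $dd^cH\ge0$ on $T^*M$ is induced by a Hermitian element of $\mathfrak g\otimes\bar{\mathfrak g}$.*

*Proof.* The forms so induced make up a finite-dimensional space. By convolution over $K$ with nonnegative real-analytic approximate identities, we may therefore assume that $H$ is real-analytic. On a small coordinate ball $U$ write $H^{p\bar q}(z)=\mathcal H^{pq}(z,\bar z)$ with $\mathcal H$ holomorphic. By Hermitian symmetry and analytic continuation, it suffices to show that each local vector field
$$v=\sum_p\mathcal H^{pq}(\cdot,w)\,\partial_p$$
belongs to $\mathfrak g$.

For $\xi\in\mathfrak n$ and $go\in U$, put $\phi_\xi(g)=\langle\mathrm{Ad}_g\xi,v(go)\rangle$. Let $\mathfrak g$ act on these functions by left-invariant vector fields. Then $x\phi_\xi=\phi_{[x,\xi]}$ for $x\in\mathfrak p$. We claim that for a root vector $\xi$,
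$$f_i\phi_\xi=\phi_{[f_i,\xi]}\quad\text{if the }\alpha_i\text{-string through its root lies in }\mathfrak n.\tag{A.1}$$

We may assume that $\alpha_i$ is marked. The string spans an $SL_2(\alpha_i)$-module contained in $\mathfrak n$. So $\mathrm{Ad}_g\xi$ is a covector at every point of the curve $g\,SL_2(\alpha_i)\,o$, and it defines a compact curve in $T^*M$. On this curve $H$ is constant. Its tangent vector is therefore null for the semipositive form $dd^cH$, and so lies in the kernel.

Pairing with $\partial/\partial\bar\xi_q$ gives
$$\partial_t\big|_{t=0}\ \big\langle\mathrm{Ad}_g\xi,\ v(g\exp(tf_i)o)\big\rangle=0$$
when $w=\overline{z(go)}$. The left side is holomorphic in $(g,w)$, and $g\mapsto z(go)$ is a submersion. So it vanishes for all $(g,w)$, which is (A.1).

Put $m_i=\langle\vartheta,\alpha_i^\vee\rangle$. Then $m_i\le1$, except that $m_1=2$ in type $C_l$. In that case, if $\alpha_1$ is marked, then another root is also marked because $M\ne\mathbb P^{2l-1}$, and so $\deg\vartheta\ge3$. Hence every $\alpha_i$-string through $\vartheta$ lies in $\mathfrak n$.

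By (A.1), $\phi_{e_\vartheta}$ is a highest weight vector of weight $\vartheta$ killed by every $f_i^{m_i+1}$. It therefore generates a quotient of the adjoint module. Taylor expansion gives $\phi_{e_\vartheta}(g)=\langle\mathrm{Ad}_ge_\vartheta,v_0\rangle$ for some $v_0\in\mathfrak g$. Fields in $\mathfrak g$ also satisfy (A.1), so we may subtract $v_0$ from $v$.

Now $W=\{\xi\in\mathfrak n:\phi_\xi\equiv0\}$ is a $\mathfrak p$-submodule containing $e_\vartheta$, and we must show that $W=\mathfrak n$. If not, let $\gamma$ be a root of $\mathfrak n$ of maximal height with $e_\gamma\notin W$.

Since $\gamma\neq\vartheta$, some $\gamma+\alpha_i$ is a root. For any such $i$, the $\alpha_i$-string through $\gamma$ must leave $\mathfrak n$, since otherwise (A.1) gives $e_\gamma\in W$. So $\gamma-\alpha_i$ is also a root, and $\alpha_i$ is the only marked root in the support of $\gamma$.

A simple root adjacent to the support and outside it could be added to $\gamma$ but not subtracted. Hence $\gamma$ has full support. Thus $\alpha_i$ is the only marked root, and the only simple root that can be added to $\gamma$. It is short, because its string has at least three elements.

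In type $G_2$ this makes $M$ the five-dimensional quadric. In the other types the string is $\gamma-\alpha_i,\gamma,\gamma+\alpha_i$. Then $\gamma$ is short and dominant, so it is the highest short root, and $\alpha_i$ has coefficient one in it. This occurs only for $(B_l,\alpha_l)$ and $(C_l,\alpha_1)$, which give the spinor varieties and $\mathbb P^{2l-1}$. All of these are Hermitian symmetric, a contradiction. ∎

**Proposition A.2.** *The map $\Lambda^2\mathfrak g\to H^0(M,\Lambda^2T_M)$ is injective.*

*Proof.* By duality, we must show that $\Lambda^2\mathfrak n$ generates $\Lambda^2\mathfrak g$ as a $G$-module. By Kostant [Kos], the kernel of the bracket $\Lambda^2\mathfrak g\to\mathfrak g$ is generated by the vectors $e_\vartheta\wedge e_{\vartheta-\alpha_i}$ for which $\vartheta-\alpha_i$ is a root. These lie in $\Lambda^2\mathfrak n$, since $\deg\vartheta\ge2$. The submodule generated by $\Lambda^2\mathfrak n$ also maps onto $\mathfrak g$, since $[\mathfrak n,\mathfrak n]\ne0$ and $\mathfrak g$ is simple. So it is all of $\Lambda^2\mathfrak g$. ∎
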